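\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{df}{Definition}
\newtheorem{Th}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{I\!H}
\newcommand{\IO}{I\Omega}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\dlog}{d\log}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\begin{titlepage}
\vspace*{3cm}
\begin{center}
{\LARGE\bf On the curious hard Lefschetz property\\[3mm] of symplectic varieties}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
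\end{center}
\vskip 2cm
\centerline{\large\bf Abstract}
\medskip
We extend the contraction with the Poisson bivector to the boundary of an
arbitrary affine log Calabi--Yau symplectic variety, and deduce the curious hard
Lefschetz theorem for its intersection cohomology. In particular, the theorem
holds for the character varieties of closed surfaces of genus at least two for all
semisimple groups, and for all even-dimensional locally acyclic cluster varieties of full rank.
\end{titlepage}

\section{Introduction}

The curious hard Lefschetz property appeared in the work of Hausel and
Rodriguez-Villegas \cite{HRV} on twisted $GL_n$-character varieties. These
varieties are affine, so the usual hard Lefschetz theorem says nothing about them.
Nevertheless their cohomology has a symmetry of the same kind, in which the weight
plays the role of the degree. One says that a variety $U$ of dimension $2m$ has this
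property with respect to a class $s\in H^2(U)$ if its cohomology is of Hodge--Tate
type and the maps
\begin{equation}\label{chl}
s^j:\ \Gr^W_{2m-2j}H^k(U)\longrightarrow \Gr^W_{2m+2j}H^{k+2j}(U)
\end{equation}
are isomorphisms for all $k$ and all $j\ge0$. When $U$ is singular, one replaces
$H^*(U)$ by the intersection cohomology $\IH^*(U)$.

For twisted $GL_n$-character varieties \eqref{chl} was conjectured in \cite{HRV}
and proved by Mellit \cite{Me} by means of a cell decomposition. It was the
motivation for the $P=W$ conjecture \cite{dCHM}, now a theorem for $GL_n$
\cite{MS,HMMS}. For an arbitrary group the character variety is singular, and
\eqref{chl} is predicted by the version of $P=W$ for intersection cohomology
proposed by de Cataldo and Maulik \cite{dCM}. Some singular cases of type $A$ are
known, see for instance \cite{FeM}. As far as we know, the case of a general
semisimple group has remained open.

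The same symmetry occurs elsewhere. Lam and Speyer \cite{LS} proved it for the
cluster varieties of full rank which satisfy the Louise condition, a recursive
strengthening of local acyclicity. In all these examples $s$ is the class of a
symplectic form. Harder \cite{Ha} gave a uniform explanation under a strong
assumption: $U$ should have a smooth normal crossing compactification on which the
form is logarithmic and everywhere nondegenerate. Such a compactification is hard
to produce, since a resolution of singularities destroys the nondegeneracy.

We use the contraction with the Poisson bivector, which also appears in the work of
Sharygin and Talalaev \cite{ST}. They wrote the
Koszul bracket of a Poisson manifold as the commutator of the differential with an
operator made from the contraction with the bivector, and they exponentiated this
operator to trivialize the bracket. Thus the contraction is not a chain map, and
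yet its exponential is a useful transformation. We work on the graded pieces of
the Hodge filtration, where the de Rham differential is absent. There the
contraction does act, and its exponential produces the curious symmetry. The whole
difficulty is to define the contraction at infinity and at the singular points.

In this note we do this for every normal affine variety with a logarithmic
symplectic form and of numerical log Kodaira dimension zero (Theorem \ref{main}).
As a consequence, \emph{the intersection cohomology of the $G$-character variety of
a closed surface of genus at least two has the curious hard Lefschetz property for
every connected semisimple group $G$}. On the way we show that these varieties have
log canonical log Calabi--Yau compactifications; for $SL_2$ and surfaces with
boundary such a statement is due to Whang \cite{Wh}. We also remove the Louise
condition from the theorem of Lam and Speyer. We do not address $P=W$ itself.

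The note is arranged as follows. In \S2 we construct a minimal compactification and
prove that it is locally a product along the boundary, up to finite covers. In \S3
we recall the intersection complexes of forms and show that on a symplectic variety
their morphisms extend across codimension two. In \S4 we prove the main theorem and
its corollaries.

\section{Logarithmic forms on a symplectic variety}

All varieties are complex and quasi-projective. Let $U$ be a normal variety of
dimension $n=2m$. A \emph{log model} of $U$ consists of a projective resolution
$\rho:U'\to U$ and a smooth projective variety $Y'\supset U'$ such that
$E=Y'\setminus U'$ is a simple normal crossing (snc) divisor. This section has three
parts.
\begin{itemize}
\item We define the class of varieties under consideration and recall the
contraction operator.
\item We find a compactification on which the symplectic form is nondegenerate in
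codimension one.
\item We use Hamiltonian vector fields to describe this compactification near the
boundary.
\end{itemize}

\paragraph{\fbox{Logarithmic symplectic forms}}
A $2$-form on $U_\reg$ is \emph{logarithmic} if it extends to a section of
$\Omega^2_{Y'}(\log E)$. This does not depend on the log model. By \cite{De} such
forms are closed, and $H^0(\Omega^2_{Y'}(\log E))=F^2H^2(U')$.

\begin{df}\label{def}
The pair $(U,\sigma)$ is a \emph{log Calabi--Yau symplectic variety} if $\sigma$ is
a logarithmic $2$-form which is nondegenerate on $U_\reg$, and $K_{Y'}+E$ has
numerical dimension zero in the sense of Nakayama.
\end{df}

Such a $U$ is a symplectic variety in the sense of Beauville: it is normal, and the
symplectic form on $U_\reg$ extends holomorphically to a resolution. Hence it has
rational singularities \cite{Be}. The divisor
\begin{equation}\label{N}
N=\operatorname{div}(\sigma^m)+E\ \sim\ K_{Y'}+E
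\end{equation}
is effective. The last condition of the definition holds whenever $N$ is
exceptional for some birational morphism from $Y'$ to a normal projective variety.

\begin{lemma}\label{class}
If $U$ has rational singularities, then $R^1\rho_*\C=0$ and
$\rho^*:F^2H^2(U)\to F^2H^2(U')$ is bijective.
\end{lemma}
\begin{proof}
We have $R^1\rho_*\cO=R^2\rho_*\cO=0$. The exponential sequence shows that
$R^1\rho_*\C=0$ and that $H^2$ of every fibre is spanned by Chern classes of line
bundles. Hence $F^2H^2$ of every fibre is zero. By the Leray spectral sequence,
$H^2(U)$ is the subspace of $H^2(U')$ of classes vanishing on all fibres. So it
contains $F^2H^2(U')$, and we conclude by strictness.
\end{proof}

In particular $\sigma$ defines a class $s\in F^2H^2(U)$, which acts on $\IH^*(U)$.

\paragraph{\fbox{Contraction}}
Let $D^\circ$ be an snc divisor in a smooth variety $Y^\circ$, and let $\sigma$ be a
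closed nondegenerate section of $\Omega^2(\log D^\circ)$. Its inverse $\pi$ is a
Poisson bivector tangent to $D^\circ$. On logarithmic forms we have the operator
$L=\sigma\wedge$ and the contraction $\Lambda$ with $\pi$, normalized by
$\Lambda\sigma=m$. The conjugation formula of \cite{ST} has the following
counterpart on forms, cf.\ \cite{FiM}:
$$
e^{\Lambda}\,d\,e^{-\Lambda}=d+[\Lambda,d].
$$
Here $[\Lambda,d]$ is the Koszul--Brylinski differential \cite{Br}, and it prevents
$\Lambda$ from acting on de Rham cohomology. But $\Lambda$ is $\cO$-linear, so it
acts on the graded pieces $\Omega^p(\log D^\circ)$ of the Hodge filtration. There
symplectic linear algebra gives
\begin{equation}\label{sl2}
[L,\Lambda]=(p-m)\cdot\mathrm{id}\qquad\text{on }\Omega^p(\log D^\circ).
\end{equation}
When $Y^\circ$ is projective, the resulting action of $\mathfrak{sl}_2$ on Hodge
cohomology is the one used by Fujiki \cite{Fu} for $D^\circ=\emptyset$, and it
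underlies the theorem of Harder \cite{Ha}.

\paragraph{\fbox{Minimal compactification}}
We use the terminology of \cite{KM}.

\begin{prop}\label{model}
Let $(U,\sigma)$ be an affine log Calabi--Yau symplectic variety. There are a
projective $\Q$-factorial dlt pair $(Y,D)$, with $D$ reduced, and a projective
birational morphism $U_1=Y\setminus D\to U$ such that
$\operatorname{div}(\sigma^m)=-D$. If $U$ is smooth, one can take $U_1=U$.
\end{prop}
\begin{proof}
Let $\overline U$ be the projective closure of $U$ for a closed embedding in an
affine space. Choose a log model with a morphism $Y'\to\overline U$, taking $U'=U$ if
$U$ is smooth. The pull-back $H$ of the hyperplane at infinity has support $E$. For
small $\varepsilon>0$ the pair $(Y',E-\varepsilon H)$ is klt, and $H$ is numerically
trivial over $\overline U$. So the $(K_{Y'}+E)$-minimal model program with scaling over
$\overline U$ terminates \cite{BCHM}. We obtain a $\Q$-factorial dlt pair $(Y_0,D_0)$,
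and $U_1=Y_0\setminus D_0$ is the preimage of $U$. Over $U$ the transform $N_0$ of the
divisor \eqref{N} is effective, exceptional and relatively nef. By the negativity
lemma it vanishes there, that is, $\Supp N_0\subset D_0$.

Next we run the absolute $(K_{Y_0}+D_0)$-minimal model program with scaling of an
ample divisor. For $\Q$-factorial projective dlt pairs of numerical dimension zero it
terminates, by Gongyo's theorem \cite{Go}. Let $(Y,D)$ be the result. The transform of
$N$ on $Y$ is effective, nef and of numerical dimension zero, so it is zero. At each
step the contracted curves are negative on the transform of $N$, hence lie in the
boundary. So $U_1$ is an open subset of $Y\setminus D$.

The program extracts no divisors. Therefore the regular functions on $U$ are regular
on $Y\setminus D$, and $U_1\to U$ extends to $Y\setminus D$. As $U_1$ is proper over
$U$, it is closed in $Y\setminus D$. Thus $U_1=Y\setminus D$.
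\end{proof}

Note that $U_1$ is again a symplectic variety. On the snc locus $Y^\circ$ of $(Y,D)$,
whose complement has codimension at least two, $\sigma$ is a nondegenerate
logarithmic form.

\paragraph{\fbox{Splitting at the boundary}}
We need a standard fact on vector fields.

\begin{lemma}\label{flow}
Let $z_1,\dots,z_k$ be regular functions on a variety $X$ which vanish at $x$, and
let $Z=\{z_1=\dots=z_k=0\}$. Suppose there are germs of holomorphic vector fields
$\theta_i$ at $x$ with $\det(\theta_iz_j)(x)\ne0$. Then $(X,x)$ and
$(Z\times\C^k,(x,0))$ have a common \'etale neighbourhood over $\C^k$.
\end{lemma}
\begin{proof}
Taking linear combinations, we may assume $\theta_iz_j=\delta_{ij}$. The map
$$(y,\tau)\mapsto\exp(\tau_1\theta_1)\cdots\exp(\tau_k\theta_k)\,y$$
is an isomorphism of analytic germs $Z\times\C^k\to X$ over $\C^k$; its inverse is
obtained by flowing back. Now apply Artin approximation \cite[Corollary 2.6]{Ar}.
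\end{proof}

\begin{prop}\label{split}
Let $(Y,D)$ be as in Proposition \ref{model}, and let $D_1,\dots,D_k$ be the
components of $D$ through a point $y$. A neighbourhood of $y$ has a finite abelian
cover $\widetilde Y$, \'etale over the complement of $D$, with the following property.
Near each point over $y$, the pair formed by $\widetilde Y$ and the preimage of $D$ is
\'etale locally isomorphic to
$$\bigl(Z\times\C^k,\ \{z_1\cdots z_k=0\}\bigr)$$
for some normal variety $Z$.
\end{prop}
\begin{proof}
Near $y$ write $r_iD_i=\operatorname{div}(g_i)$, and let $\widetilde Y$ be the normalized
cover obtained by adjoining $z_i=g_i^{1/r_i}$. It is \'etale wherever all $D_i$ are
Cartier, in particular over $Y^\circ$ and outside $D$. Put
$\widetilde D_i=\operatorname{div}(z_i)$. The pair $(\widetilde Y,\sum\widetilde D_i)$ is
dlt, and all its log canonical centres meet the preimage of $Y^\circ$
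\cite[Proposition 5.20]{KM}. Over $Y^\circ$ the sets $\widetilde D_i$ and
$\widetilde D_i\cap\widetilde D_j$ are smooth. By \cite[Theorem 4.16]{Ko} each of them is
therefore a disjoint union of normal varieties. By adjunction and
\cite[Theorem 5.22]{KM}, $\widetilde D_i$ has rational singularities. Fix a point $x$
over $y$.

On the snc locus of $(\widetilde Y,\sum\widetilde D_i)$ the form $\sigma$ is logarithmic and
nondegenerate. This locus contains all codimension one points of $\widetilde D_i$,
because $\widetilde D_i$ is a normal Cartier divisor and its intersections with the other
$\widetilde D_j$ are log canonical centres. The residue $\alpha_i$ of $\sigma$ along
$\widetilde D_i$ is thus a closed $1$-form, defined in codimension one, with logarithmic
poles along $\widetilde D_i\cap\widetilde D_j$. Its residues $a_{ij}$ there are constant
near $x$. So
$$\alpha_i-\sum_{j\ne i}a_{ij}\dlog z_j$$
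is a closed holomorphic form on the smooth locus of $\widetilde D_i$ near $x$. On a variety
with rational singularities such a form extends to a resolution
\cite[Corollary 1.8]{KS}. By Lemma \ref{class} it is then the differential of a
holomorphic function near $x$. Extend this function to a germ $t_i$ on $\widetilde Y$,
and define a logarithmic vector field $\xi_i$ on the snc locus by
$$
\imath_{\xi_i}\sigma=dt_i+\sum_{j\ne i}a_{ij}\dlog z_j .
$$

At a general point of $\widetilde D_i$, complete $z_i$ to a coordinate system. The right
hand side and $\imath_{z_i\partial/\partial z_i}\sigma$ have the same image $\alpha_i$ in
$\Omega^1(\log\widetilde D_i)|_{\widetilde D_i}$. Since $\sigma$ is nondegenerate,
$$\xi_i=z_i\frac{\partial}{\partial z_i}+z_i\cdot(\text{a logarithmic vector field}).$$
Hence $\theta_i=\xi_i/z_i$ is holomorphic in codimension one, and by normality it is a
vector field on $(\widetilde Y,x)$. We have $\theta_iz_i=1$ on $\widetilde D_i$, and
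$\theta_iz_j=0$ on $\widetilde D_j$ for $j\ne i$. So $(\theta_iz_j)(x)$ is the identity
matrix, and Lemma \ref{flow} applies.
\end{proof}

\begin{rem}\rm
If $U$ is smooth, then $Z$ is smooth, since $Z\times(\C^*)^k$ is locally \'etale
equivalent to $U$. So $U$ has a normal crossing \emph{orbifold} compactification on
which $\sigma$ is everywhere nondegenerate. In this case the assumption of \cite{Ha}
holds automatically, up to quotient singularities.
\end{rem}

\section{Intersection complexes of forms}

In this section we recall the coherent complexes which compute the Hodge filtration
on intersection cohomology, and we bound their cohomology sheaves in the symplectic case.

\paragraph{\fbox{Hodge modules}}
Let $Y$ be a normal variety of dimension $n$, and let $j:U_1\to Y$ be the complement
of an effective $\Q$-Cartier divisor $D$. Then $j_*\IC_{U_1}$ and $j_!\IC_{U_1}$ are mixed
Hodge modules. We put
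$$
\cK^p_*=\Gr^F_{-p}\DR(j_*\IC_{U_1})[p-n],\qquad
\cK^p_!=\Gr^F_{-p}\DR(j_!\IC_{U_1})[p-n].
$$
These are objects of $D^b_{\rm coh}(Y)$, zero unless $0\le p\le n$. If $D$ is empty,
both are denoted by $\IO^p_Y$. Write $A^\vee=R\mathcal{H}om(A,\omega^\bullet_Y)[-n]$. We
use the following results of Saito \cite{Sa1,Sa2}; see also \cite[\S4]{KS}.

\begin{description}
\item[\rm(a)] On the snc locus, $\cK^p_*=\Omega^p(\log D)$ and
$\cK^p_!=\Omega^p(\log D)(-D)$, with $D$ taken reduced.
\item[\rm(b)] The functor $\Gr^F\DR$ is defined on the derived category of mixed
Hodge modules. It commutes with projective direct images, \'etale pull-backs and
exterior products. If $Y$ is projective, then
$H^q(Y,\cK^p_*)=\Gr_F^p\IH^{p+q}(U_1)$.
\item[\rm(c)] Let $f:Y'\to Y$ be a projective log resolution and
$E=f^{-1}(D)_{\rm red}$. By the decomposition theorem, $\IC_{U_1}$ is a direct summand of
$f_*\Q_{Y'\setminus E}[n]$. Hence $\cK^p_*$ is a direct summand of
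$Rf_*\Omega^p_{Y'}(\log E)$. We denote the inclusion and the projection by $\iota$ and
$\mathrm{pr}$.
\item[\rm(d)] $(\cK^p_*)^\vee\cong\cK^{n-p}_!$.
\item[\rm(e)] $\cH^q(\IO^p_Y)=0$ for $q<0$ and for $p+q>n$. For $x\in Y$ the filtered
de Rham complex gives a spectral sequence of analytic stalks
$$E_1^{p,q}=\cH^q(\IO^p_Y)^{\rm an}_x\ \Longrightarrow\ \cH^{p+q-n}(\IC_Y)_x\otimes\C.$$
\end{description}

\paragraph{\fbox{Extension of morphisms}}
\begin{df}
A complex $A\in D^b_{\rm coh}(Y)$ is \emph{thin} if $\cH^q(A)=0$ for $q<0$, and
$\operatorname{codim}\Supp\cH^q(A)\ge 2q+2$ for all $q\ge1$.
\end{df}

The next lemma is the usual property of intermediate extensions, in the setting of
perverse coherent sheaves \cite{AB}.

\begin{lemma}\label{ext}
Suppose that $A$ and $B^\vee$ are thin, and let $S\subset Y$ be closed of codimension
at least two. Then the restriction
$\Hom(A,B)\to\Hom(A|_{Y\setminus S},B|_{Y\setminus S})$ is bijective.
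\end{lemma}
\begin{proof}
Let $\eta\in S$ be a scheme point of codimension $c\ge2$ in $Y$, and put
$e=\lfloor c/2\rfloor-1$. The stalks $A_\eta$ and $B^\vee_\eta$ lie in degrees $\le e$.
By local duality $H^q_\eta(B)$ is Matlis dual to $\cH^{c-q}(B^\vee)_\eta$, so
$R\Gamma_\eta B$ lies in degrees $\ge c-e$. Therefore
$R\Hom(A_\eta,R\Gamma_\eta B)$ lies in degrees $\ge c-2e\ge2$. Filtering
$R\Gamma_SB$ by the codimension of the support, we see that $R\Hom(A,R\Gamma_SB)$ also
lies in degrees $\ge2$. The localization triangle gives the claim.
\end{proof}

In particular, if $A$, $B$ and their duals are thin, then a morphism $A\to B$ which is
invertible outside $S$ is invertible, because its inverse extends.

\paragraph{\fbox{Symplectic singularities}}
The symplectic symmetry of intersection cohomology was studied by Tighe \cite{Ti} for
isolated singularities; see also \cite{dCKS} for related Hodge theory of singular
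symplectic spaces. We need it in the following local form. We claim no priority for
this auxiliary statement and include a proof.

\begin{prop}\label{thin}
If $X$ is a symplectic variety, then all the complexes $\IO^p_X$ are thin.
\end{prop}
\begin{proof}
We use induction on $n=\dim X=2m$, the case $m=0$ being trivial. The Poisson bracket
of $X_\reg$ extends to $X$ by normality.

Suppose first that $\{f,g\}(x)\ne0$ for some functions $f,g$ vanishing at $x$. By
Lemma \ref{flow}, applied to their Hamiltonian fields, $X$ is \'etale locally
$Z\times\C^2$, where $Z=\{f=g=0\}$. Near $x$ the variety $Z$ has rational singularities,
and $\sigma$ is nondegenerate on $Z_\reg$. So $Z$ is symplectic by
\cite[Corollary 1.8]{KS}. By induction and (b), the claim holds near $x$.

A symplectic variety has finitely many symplectic leaves \cite[Theorem 2.3]{Ka1}, so
only finitely many points remain. Let $x$ be one of them, and shrink $X$ so that it is
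the only one. Since $x$ has codimension $2m$, it is enough to show that
\begin{equation}\label{van}
\cH^q(\IO^p_X)_x=0\qquad\text{for all }q\ge m\text{ and all }p.
\end{equation}
For $p+q>n$ this is (e).

Let $p+q<n$ and $q\ge m$. Then $p=m-j$ with $j\ge1$, and $m-j<q<m+j$. Put
$A=\IO_X^{m-j}$ and $B=\IO_X^{m+j}\cong A^\vee$. The form $\sigma$ is holomorphic on a
resolution, so (c) gives a morphism
$\mathrm{pr}\circ(\sigma^j\wedge)\circ\iota:A\to B$. It is invertible on $X_\reg$, and
hence on $X\setminus x$ by Lemma \ref{ext}. Writing $u:X\setminus x\to X$ for the
inclusion, we get a commutative square
$$
\begin{array}{ccc}
\cH^q(A)_x&\longrightarrow&(R^qu_*u^*A)_x\\
\downarrow& &\downarrow\wr\\
\cH^q(B)_x&\longrightarrow&(R^qu_*u^*B)_x .
\end{array}
$$
By (e) both $\cH^q(B)$ and $\cH^{n-q}(B)$ vanish. The second vanishing gives
$H^q_x(A)=0$ by local duality, so the top arrow is injective. The first then gives
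$\cH^q(A)_x=0$.

Finally let $p+q=n$ and $q\ge m$, and consider the spectral sequence in (e). The
differentials leaving $E_r^{p,q}$ land in total degree $n+1$, where all terms are zero.
Those entering it come from $E_r^{p-r,q+r-1}$, which is zero by the previous paragraph.
So $E_1^{p,q}$ is a subquotient of $\cH^0(\IC_X)_x\otimes\C$, which vanishes because
$n>0$. This proves \eqref{van}.
\end{proof}

\section{Main theorem}

Let $(U,\sigma)$ be an affine log Calabi--Yau symplectic variety of dimension $2m$, and
let $(Y,D)$ and $U_1$ be as in Proposition \ref{model}. We first extend the operators
$L$ and $\Lambda$ from the snc locus $Y^\circ$ to the whole of $Y$.

\subsection{Contraction on the complexes $\cK^p_*$}

\begin{lemma}\label{thinY}
All the complexes $\cK^p_*$ and $\cK^p_!$ on $Y$ are thin.
\end{lemma}
\begin{proof}
On $U_1$ this is Proposition \ref{thin}. Near a point of $D$ take the cover
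$\widetilde Y$ of Proposition \ref{split}. It is finite and \'etale over $U_1$, so
$\IC_{U_1}$ is a direct summand of the direct image of its pull-back. By (b) it is
enough to treat the corresponding complexes on $\widetilde Y$.

Pass to a common \'etale neighbourhood of $\widetilde Y$ and $Z\times\C^k$, and let
$\Delta=\{z_1\cdots z_k=0\}\subset\C^k$. By (a) and (b) we have there
$$
\cK^p_*\cong\bigoplus_i\IO_Z^{p-i}\boxtimes\Omega^i_{\C^k}(\log\Delta),\qquad
\cK^p_!\cong\bigoplus_i\IO_Z^{p-i}\boxtimes\Omega^i_{\C^k}(\log\Delta)(-\Delta).
$$
The second factors are free. So the support of each cohomology sheaf has the form
$S\times\C^k$, and none of its components lies in the boundary. Its codimension can
therefore be computed outside the boundary, where the bound is already known.
\end{proof}

\begin{prop}\label{oper}
The operators $L$ and $\Lambda$ extend uniquely from $Y^\circ$ to morphisms
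$$L:\cK^p_*\to\cK^{p+2}_*,\qquad\Lambda:\cK^p_*\to\cK^{p-2}_*$$
in $D^b_{\rm coh}(Y)$, and $[L,\Lambda]=(p-m)\cdot\mathrm{id}$ on $\cK^p_*$. The map
induced by $L$ on $\Gr_F\IH^*(U_1)$ is the multiplication by $s$.
\end{prop}
\begin{proof}
By Lemma \ref{thinY} and (d), Lemma \ref{ext} applies to any two of the complexes
$\cK^p_*$. This gives the existence and uniqueness of the extensions. The relation
follows from \eqref{sl2} by uniqueness.

Choose the resolution in (c) to be an isomorphism over $Y^\circ$. As $\sigma$ is a
section of $\Omega^2_{Y'}(\log E)$, the morphism
$\mathrm{pr}\circ(\sigma\wedge)\circ\iota$ is defined, and by uniqueness it equals $L$. On
cohomology it induces $\mathrm{pr}\circ(s\,\cup)\circ\iota$. The class $s$ comes from
$U_1$, and $\iota$ comes from a morphism of constructible complexes on $U_1$. So $\iota$
commutes with the multiplication by $s$, which proves the last claim.
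\end{proof}

\subsection{Proof of the main theorem}

Let $I^{p,q}$ denote Deligne's splitting of a mixed Hodge structure. We say that
$s\in H^2(U)$ is \emph{of Tate type} if $s\in I^{2,2}$ and its image in $\Gr^W_4H^2(U)$
is real. Every real class in $F^2H^2(U)$ is of Tate type.

\begin{Th}\label{main}
Let $(U,\sigma)$ be an affine log Calabi--Yau symplectic variety of dimension $2m$, and
let $s\in H^2(U)$ be the class of $\sigma$. Then
\begin{equation}\label{HL}
s^j:\ \Gr_F^{m-j}\IH^k(U)\longrightarrow\Gr_F^{m+j}\IH^{k+2j}(U)
\end{equation}
is an isomorphism for all $k$ and all $j\ge0$. If $s$ is of Tate type, then $\IH^*(U)$
is of Hodge--Tate type and has the curious hard Lefschetz property \eqref{chl}.
\end{Th}
\begin{proof}
Fix $q$. By Proposition \ref{oper}, the operators $L$ and $\Lambda$ make
$$\bigoplus_pH^q(Y,\cK^p_*)=\bigoplus_p\Gr_F^p\IH^{p+q}(U_1)$$
a finite-dimensional $\mathfrak{sl}_2$-module, in which the $p$-th summand has weight
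$p-m$. So $e^Le^{-\Lambda}e^L$ interchanges the summands with $p=m-j$ and $p=m+j$, and
$L^j$ is an isomorphism from the first to the second. This is \eqref{HL} for $U_1$. By
the decomposition theorem, $\IH^*(U)$ is a direct summand of $\IH^*(U_1)$, compatibly
with the mixed Hodge structures and the action of $H^*(U)$. Hence \eqref{HL} holds
for $U$.

Now let $s$ be of Tate type. Deligne's splitting is compatible with products, so $s$
maps $I^{p,q}$ to $I^{p+2,q+2}$. Let $h^{p,q}$ be the dimension of $I^{p,q}$ in the total
space $\IH^*(U)$. By \eqref{HL}, for each $d$ the function $p\mapsto h^{p,p+d}$ is
symmetric about $m$. Apply this also to $-d$ and use $h^{p,q}=h^{q,p}$: the same
function is symmetric about $m-d$. A function with finite support and two different
centres of symmetry is zero. So $h^{p,q}=0$ for $p\ne q$. Then $\Gr_F^p=\Gr^W_{2p}$, and
\eqref{HL} becomes \eqref{chl}.
\end{proof}

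\paragraph{\fbox{Character varieties}}
The hypotheses of the theorem can be checked by one more contraction with a bivector.

\begin{prop}\label{crit}
Let $\overline U$ be a normal projective variety of dimension $2m$, and let
$U\subset\overline U$ be an affine open subset with reduced complement $B$. Assume that
\begin{description}
\item[\rm(i)] on $\overline U_\reg$ there is a bivector $\pi$ with $\pi^m\ne0$, which is
tangent to $B$ at its generic points;
\item[\rm(ii)] there is a class $s\in F^2H^2(U)$ with $s^m\ne0$.
\end{description}
Then $s$ is the class of a form $\sigma$ for which $(U,\sigma)$ is a log Calabi--Yau
symplectic variety. Moreover $(\overline U,B)$ is log canonical and
$K_{\overline U}+B\sim0$.
\end{prop}
\begin{proof}
Take a log model with a morphism $Y'\to\overline U$. The class $\rho^*s$ is represented by
a logarithmic form $\sigma$. Let $S\subset U$ be a proper closed subset outside which
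$\rho$ is an isomorphism, and put $n=2m$. In the exact sequence of mixed Hodge structures
$$H^{n-1}(\rho^{-1}S)\to H^n(U)\to H^n(U')\oplus H^n(S)$$
the cohomology of $S$ and of $\rho^{-1}S$ has $F^n=0$, since these varieties have
dimension less than $n$. So $\rho^*$ is injective on $F^nH^n(U)$, and $\sigma^m\ne0$.

The contraction $\langle\pi^m,\sigma^m\rangle$ is thus a nonzero rational function on
$\overline U$. It is regular on $U_\reg$. It is also regular at the generic points of $B$,
where $\pi$ and $\sigma$ are both logarithmic. Hence it is a nonzero constant. It follows
that $\sigma$ is nondegenerate on $U_\reg$ and that
$\operatorname{div}(\sigma^m)=-B$ on $\overline U$. So the divisor \eqref{N} is
exceptional over $\overline U$, and Definition \ref{def} is satisfied. The pair
$(\overline U,B)$ is log canonical because $\operatorname{div}(\sigma^m)\ge-E$ on $Y'$.
\end{proof}

\begin{cor}\label{char}
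Let $G$ be a connected complex semisimple group and $\Sigma$ a closed oriented surface of
genus $g\ge2$. Let $M$ be a connected component of $\Hom(\pi_1\Sigma,G)/\!\!/G$. Then
$\IH^*(M)$ is of Hodge--Tate type and has the curious hard Lefschetz property. Moreover
$M$ has a normal projective compactification $\overline M$, with reduced boundary $B$,
such that $(\overline M,B)$ is log canonical and $K_{\overline M}+B\sim0$.
\end{cor}
\begin{proof}
Let $\mu:G^{2g}\to G$ be the product of commutators and $R=\mu^{-1}(1)$. The variety $M$
is normal of dimension $2m=(2g-2)\dim G$ \cite{HSS}. We verify the conditions of
Proposition \ref{crit} with a real class $s$; Theorem \ref{main} then applies.

\emph{The bivector.} The Atiyah--Bott--Goldman bracket on $M$ is generically
nondegenerate. It is induced on invariant functions by a bivector on $G^{2g}$ which is a
combination, with constant coefficients, of products of left and right invariant vector
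fields \cite{AKM}. Embed $G$ in some $SL(V)$. Let $P_a\subset\cO(M)$ be the image of the
$G$-invariant polynomials of degree $\le a$ on $\operatorname{End}(V)^{2g}$. Left and right
invariant vector fields are linear in the matrix entries. Applying the Reynolds operator,
we get $\{P_a,P_b\}\subset P_{a+b}$.

So $P=\bigoplus P_at^a$ is a graded Poisson domain in which $t$ is central. It is finitely
generated, being a quotient of a ring of invariants. Let $\overline M$ be the
normalization of $\operatorname{Proj}P$; the open set $\{t\ne0\}$ is $M$. Poisson brackets
and derivations extend to the normalization \cite{Ka2}. For $h\in P$ homogeneous of degree
$a>0$, the boundary is cut out on $\{h\ne0\}$ by $u=t^a/h$, and
$\{u,\cdot\}/u=-\{h,\cdot\}/h$ is a regular derivation. At a general point of the
boundary, $u$ is a unit times a power of a reduced equation $z$. Hence $\{z,\cdot\}/z$ is
regular too. This proves (i).

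\emph{The class.} Its Hodge type is known from \cite{Sh}; here is a direct argument. Fix a
maximal compact subgroup $K\subset G$, and let $\chi$ be the Cartan $3$-form of the Killing
form. Its class in $H^3(G,1)=H^3(G)$ is real and of type $(2,2)$ \cite{De}. We have
$\mu^*\chi=-d\omega$ on $K^{2g}$, where $\omega$ is the quasi-Hamiltonian form of
\cite{AMM}. So $\mu^*[\chi]\in H^3(G^{2g},R)$ maps to zero in $H^3(G^{2g})$. Since
$H^2(G^{2g},\R)=0$, it is the coboundary of a unique class $\tilde s\in H^2(R,\R)$. By
strictness, $\tilde s\in F^2$.

The variety $R$ retracts by deformation onto its Kempf--Ness set, whose quotient by $K$ is
homeomorphic to $R/\!\!/G$ \cite{Ne}. The fibres of this proper quotient map are orbits
$K/H$, and they are homotopy equivalent to the closed orbits $G/H^\C$. As $K$ is
semisimple, $H^1(K/H,\R)=0$. By the Leray spectral sequence, $H^2(R/\!\!/G)$ is the subspace
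of $H^2(R)$ of classes vanishing on all closed orbits. The space $H^2(G/H^\C)$ is spanned
by Chern classes of homogeneous line bundles, so its $F^2$ is zero. Thus $\tilde s$
descends, and it gives a real class $s\in F^2H^2(M)$.

\emph{Its top power.} The component $M$ contains an irreducible representation in $K$
\cite{Li,Ra}. Let $R_K$ be the connected component of $R\cap K^{2g}$ through it. Near
$1\in K$ write $\chi=d\varpi$, using the radial homotopy in exponential coordinates. In a
neighbourhood of $R_K$ in $K^{2g}$ the form $\omega+\mu^*\varpi$ is symplectic, and $R_K$ is the
zero fibre of a moment map \cite[\S3]{AMM}. By construction its class restricts to
$\pm\tilde s$ on $R_K$. So $R_K/K$ is a compact symplectic quotient, of real dimension $2m$.

By Sjamaar's theorem \cite{Sj}, the reduced form on such a quotient defines a real
cohomology class with nonzero top power, even when the quotient is singular. This class
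and the restriction of $\pm s$ have the same pull-back to $R_K$. The map
$H^2(R_K/K,\R)\to H^2(R_K,\R)$ is injective by the Leray argument above, so the two classes
coincide. Hence $s^m\ne0$, which proves (ii).
\end{proof}

\paragraph{\fbox{Cluster varieties and discussion}}

\begin{cor}\label{torus}
Let $U$ be a smooth affine variety containing a dense open torus $T=(\C^*)^{2m}$. Suppose
that a form $\sum b_{ij}\dlog x_i\wedge\dlog x_j$ on $T$, with real $b_{ij}$, extends to a
symplectic form $\sigma$ on $U$. Then $H^*(U)$ is of Hodge--Tate type and has the curious
hard Lefschetz property with respect to $[\sigma]$.
\end{cor}
\begin{proof}
Take a log model with a birational morphism $Y'\to(\mathbb P^1)^{2m}$ given by the $x_i$.
The form $\sigma$ is holomorphic on $U'$ and has logarithmic poles at the generic points
of $E$, so it is logarithmic. Its top power is a constant multiple of the invariant volume
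form of $T$. Therefore the divisor \eqref{N} is exceptional over $(\mathbb P^1)^{2m}$. The
kernel of $H^2(U)\to H^2(T)$ is spanned by classes of divisors. So $H^2(U)$ is of
Hodge--Tate type, and $\Gr^W_4H^2(U)$ embeds in $H^2(T)$, where $[\sigma]$ is real. Thus
$[\sigma]$ is of Tate type, and Theorem \ref{main} applies.
\end{proof}

\begin{cor}
Let $U$ be an even-dimensional locally acyclic cluster variety of full rank, with frozen
variables inverted. Then $H^*(U)$ has the curious hard Lefschetz property with respect to
every Gekhtman--Shapiro--Vainshtein form of full rank with real coefficients.
\end{cor}
\begin{proof}
By \cite{Mu}, $U$ is a smooth affine variety and its ring of functions is the upper cluster
algebra. So the union of the cluster tori has complement of codimension at least two. The
form is log-canonical and nondegenerate on each of these tori \cite{GSV,LS}. Hence it
extends to a symplectic form on $U$, and Corollary \ref{torus} applies.
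\end{proof}

The same proof works for every upper cluster algebra of full rank whose spectrum is a
smooth variety of even dimension.

None of the hypotheses of Theorem \ref{main} can simply be dropped. On $\C^2$ the standard
form is not logarithmic, and \eqref{HL} fails. Next consider $\dlog x\wedge\dlog y$ on open
subsets of $(\C^*)^2$. If we remove the curve $x+y=1$, the variety is affine but not log
Calabi--Yau; here $\Gr_F^2H^2$ has dimension three, while $H^0$ has dimension one. If we
remove a point, the variety is log Calabi--Yau but not affine; here $\Gr_F^2H^3\ne0$, while
$\Gr^0_FH^1=0$.

\begin{thebibliography}{HMMS}

\bibitem[AKM]{AKM} A. Alekseev, Y. Kosmann-Schwarzbach, E. Meinrenken, \emph{Quasi-Poisson
manifolds}, Canad. J. Math. 54 (2002).

\bibitem[AMM]{AMM} A. Alekseev, A. Malkin, E. Meinrenken, \emph{Lie group valued moment
maps}, J. Differential Geom. 48 (1998).

\bibitem[AB]{AB} D. Arinkin, R. Bezrukavnikov, \emph{Perverse coherent sheaves}, Mosc. Math.
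J. 10 (2010).

\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local
rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem[Be]{Be} A. Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal
models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Br]{Br} J.-L. Brylinski, \emph{A differential complex for Poisson manifolds},
J. Differential Geom. 28 (1988).

\bibitem[dCHM]{dCHM} M. de Cataldo, T. Hausel, L. Migliorini, \emph{Topology of Hitchin
systems and Hodge theory of character varieties: the case $A_1$}, Ann. of Math. 175 (2012).

\bibitem[dCKS]{dCKS} M. de Cataldo, Y.-J. Kim, C. Schnell, \emph{Meromorphic group actions
and the support theorem for Lagrangian fibrations}, arXiv:2607.12312.

\bibitem[dCM]{dCM} M. de Cataldo, D. Maulik, \emph{The perverse filtration for the Hitchin
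fibration is locally constant}, Pure Appl. Math. Q. 16 (2020).

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971),
44 (1974).

\bibitem[FeM]{FeM} C. Felisetti, M. Mauri, \emph{$P=W$ conjectures for character varieties
with symplectic resolution}, J. \'Ec. polytech. Math. 9 (2022).

\bibitem[FiM]{FiM} D. Fiorenza, M. Manetti, \emph{Formality of Koszul brackets and
deformations of holomorphic Poisson manifolds}, Homology Homotopy Appl. 14 (2012).

\bibitem[Fu]{Fu} A. Fujiki, \emph{On the de Rham cohomology group of a compact K\"ahler
symplectic manifold}, Adv. Stud. Pure Math. 10 (1987).

\bibitem[GSV]{GSV} M. Gekhtman, M. Shapiro, A. Vainshtein, \emph{Cluster algebras and
Weil--Petersson forms}, Duke Math. J. 127 (2005).

\bibitem[Go]{Go} Y. Gongyo, \emph{On the minimal model theory for dlt pairs of numerical log
Kodaira dimension zero}, Math. Res. Lett. 18 (2011).

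\bibitem[Ha]{Ha} A. Harder, \emph{Mixed Hodge structures in log symplectic geometry}, arXiv
preprint (2020).

\bibitem[HMMS]{HMMS} T. Hausel, A. Mellit, A. Minets, O. Schiffmann, \emph{$P=W$ via
$\mathcal H_2$}, arXiv preprint (2022).

\bibitem[HRV]{HRV} T. Hausel, F. Rodriguez-Villegas, \emph{Mixed Hodge polynomials of
character varieties}, Invent. Math. 174 (2008).

\bibitem[HSS]{HSS} H.-C. Herbig, G. Schwarz, C. Seaton, \emph{When does the zero fiber of the
moment map have rational singularities?}, Geom. Topol. 28 (2024).

\bibitem[Ka1]{Ka1} D. Kaledin, \emph{Symplectic singularities from the Poisson point of
view}, J. Reine Angew. Math. 600 (2006).

\bibitem[Ka2]{Ka2} D. Kaledin, \emph{Normalization of a Poisson algebra is Poisson}, Proc.
Steklov Inst. Math. 264 (2009).

\bibitem[KS]{KS} S. Kebekus, C. Schnell, \emph{Extending holomorphic forms from the regular
locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. 34 (2021).

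\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge
Univ. Press, 2013.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties},
Cambridge Univ. Press, 1998.

\bibitem[LS]{LS} T. Lam, D. Speyer, \emph{Cohomology of cluster varieties, I: Locally acyclic
case}, Algebra Number Theory 16 (2022).

\bibitem[Li]{Li} J. Li, \emph{The space of surface group representations}, Manuscripta Math.
78 (1993).

\bibitem[MS]{MS} D. Maulik, J. Shen, \emph{The $P=W$ conjecture for $GL_n$}, Ann. of Math.
200 (2024).

\bibitem[Me]{Me} A. Mellit, \emph{Cell decompositions of character varieties}, arXiv preprint
(2019).

\bibitem[Mu]{Mu} G. Muller, \emph{Locally acyclic cluster algebras}, Adv. Math. 233 (2013).

\bibitem[Ne]{Ne} A. Neeman, \emph{The topology of quotient varieties}, Ann. of Math. 122
(1985).

\bibitem[Ra]{Ra} A. Ramanathan, \emph{Stable principal bundles on a compact Riemann surface},
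Math. Ann. 213 (1975).

\bibitem[Sa1]{Sa1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).

\bibitem[Sa2]{Sa2} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

\bibitem[ST]{ST} G. Sharygin, D. Talalaev, \emph{On the Lie-formality of Poisson manifolds},
J. K-Theory 2 (2008).

\bibitem[Sh]{Sh} V. Shende, \emph{The weights of the tautological classes of character
varieties}, Int. Math. Res. Not. (2017).

\bibitem[Sj]{Sj} R. Sjamaar, \emph{A de Rham theorem for symplectic quotients}, Pacific J.
Math. 220 (2005).

\bibitem[Ti]{Ti} B. Tighe, \emph{The LLV algebra for primitive symplectic varieties with
isolated singularities}, arXiv preprint (2022).

\bibitem[Wh]{Wh} J. P. Whang, \emph{Global geometry on moduli of local systems for surfaces
with boundary}, Compos. Math. 156 (2020).

\end{thebibliography}

\end{document}
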